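\documentclass[10pt,leqno]{amsart}
\usepackage[letterpaper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\DD}{\mathrm D_{\mathrm{dR}}}
\newcommand{\op}{\mathrm{op}}
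\newcommand{\id}{\operatorname{id}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Categorical reconstruction from $\cD$-modules]{Categorical reconstruction from $\cD$-modules: open varieties and the quotient by a delta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study Orlov's conjecture that a smooth complex variety is determined by its derived category of coherent $\cD$-modules, without assuming completeness. For quasi-projective varieties that are not covered by affine lines, we prove it when the canonical bundle is big and when the variety is obtained by deleting a point. The first case contains all varieties of log general type and all affine varieties of non-negative log Kodaira dimension. The second shows that every non-uniruled smooth projective variety is determined by the quotient of its category by one delta function. In the quasi-affine case we also determine all equivalences. The proof passes to cotangent bundles in positive characteristic, where we show that general point objects are preserved although the canonical bundle is trivial.
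\end{abstract}
\maketitle

\section{Introduction}

\subsection{Reconstruction from $\cD$-modules}
Coherent sheaves give a derived invariant that sometimes determines a variety, as in the theorem of Bondal and Orlov \cite{BO01}, and sometimes does not, as for dual abelian varieties. There is a de Rham counterpart. For a smooth complex variety $X$, put
\[
\DD(X):=\Db(\coh\cD_X).
\]
Favero proved that this category does determine an abelian variety \cite{Fav12}, a result also credited to Arinkin. The general statement is attributed to Orlov.

\begin{conjecture}\label{conj:orlov}
A $\C$-linear equivalence $\DD(X)\simeq\DD(Y)$ implies $X\cong Y$.
\end{conjecture}

For affine $X$, this asks whether the derived Morita class of the ring $\cD(X)$ determines $X$. It therefore contains the older isomorphism and Morita problems for rings of differential operators on smooth varieties, surveyed in \cite{BW04}.

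Some hypothesis is necessary. The Fourier transform identifies $\cD$-modules on a vector bundle with $\cD$-modules on its dual \cite{Bry86}. For $\OO_{\PP^{n-1}}(-1)$ with $n\geq2$, it gives
\begin{equation}\label{eq:fourier}
\DD(\operatorname{Bl}_0\A^n)\simeq\DD(\PP^n\setminus\{\mathrm{pt}\}),
\end{equation}
and these varieties are not isomorphic. We call $X$ \emph{$\A^1$-uniruled} if there is a dominant morphism $T\times\A^1\to X$, with $T$ a variety, that is nonconstant on $\{t\}\times\A^1$ for general $t$. Both sides of \eqref{eq:fourier} have this property. A variety of non-negative log Kodaira dimension does not have it, and neither does an open subset of a non-uniruled projective variety.

Throughout, $X$ and $Y$ are smooth, connected, quasi-projective, and of positive dimension. Equivalences are $\C$-linear equivalences of the standard dg enhancements. The bounded derived category of a small abelian category has a unique enhancement \cite{CNS22}, so a triangulated equivalence suffices in Theorems~\ref{thm:main}, \ref{thm:delta}, and \ref{thm:cotangent}.

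\subsection{Point objects and the canonical bundle}
For coherent sheaves, one recognizes points through the Serre functor, and a big canonical bundle forces an equivalence to be generically a graph \cite{BO01,Kaw02}. The space on which $\cD$-modules live is $T^*X$, whose canonical bundle is trivial, so this argument gives nothing. We replace it by a deformation argument that applies under either of the following conditions.
\begin{itemize}
\item[(B)] The line bundle $\omega_X$ is \emph{big}: $H^0(X,\omega_X^m\otimes H^{-1})\neq0$ for some $m>0$ and some ample line bundle $H$ on $X$.
\item[(P)] The variety is \emph{punctured}: $X=X^+\setminus\{x\}$ for a smooth quasi-projective variety $X^+$ and a closed point $x\in X^+$.
\end{itemize}
No growth condition at infinity is imposed in (B). It holds for varieties of log general type. It also holds for every quasi-affine variety, since all line bundles on such a variety are ample.

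\subsection{Main results}
The first theorem is the reconstruction statement. It is proved in Section~\ref{sec:base}.

\begin{theorem}\label{thm:main}
Suppose that $X$ satisfies \textup{(B)} or \textup{(P)} and is not $\A^1$-uniruled. If $\DD(X)\simeq\DD(Y)$, then $X\cong Y$.
\end{theorem}

No further hypothesis is placed on $Y$. The left side of \eqref{eq:fourier} satisfies (B) and the right side satisfies (P), so the condition on affine lines cannot be omitted in either case.

Condition (P) has a categorical meaning. The delta function $\delta_x$ is an exceptional object, and passing to the Verdier quotient by it deletes the point $x$. After this step no positivity is needed.

\begin{theorem}\label{thm:delta}
Let $X$ and $Y$ be smooth projective varieties, with $X$ not uniruled, and let $x\in X$ and $y\in Y$. If
\[
\DD(X)/\langle\delta_x\rangle\simeq\DD(Y)/\langle\delta_y\rangle,
\]
then there is an isomorphism $X\cong Y$ taking $x$ to $y$.
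\end{theorem}

Both theorems follow from a statement that allows affine lines. A birational map is called \emph{proper} if the closure of its graph is proper over both factors.

\begin{theorem}\label{thm:cotangent}
Suppose that $X$ satisfies \textup{(B)} or \textup{(P)}. If $\DD(X)\simeq\DD(Y)$, then there is a proper birational map $T^*Y\dashrightarrow T^*X$. If $X$ is quasi-affine, this map is an isomorphism.
\end{theorem}

In particular, every partner of an affine variety is affine. Our last theorem describes the equivalences themselves. Let $\Pic^\natural(X)$ be the group of algebraic line bundles with integrable connection, with no regularity condition at infinity.

\begin{theorem}\label{thm:standard}
Let $X$ be quasi-affine and not $\A^1$-uniruled. Every equivalence $\DD(X)\to\DD(Y)$ has the form
\[
\cM\longmapsto g_*(\cL\otimes_{\OO_X}\cM)[i],
\qquad g:X\xrightarrow{\sim}Y,\quad\cL\in\Pic^\natural(X),\quad i\in\Z.
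\]
Hence $\Aut\DD(X)\cong\Z\times\bigl(\Pic^\natural(X)\rtimes\Aut(X)\bigr)$.
\end{theorem}

The table lists the principal cases.
\begin{center}\small
\begin{tabular}{lll}
\toprule
hypothesis on $X$&category&reconstructed datum\\\midrule
log general type&$\DD(X)$&$X$\\
quasi-affine, not $\A^1$-uniruled&$\DD(X)$&$X$, with all equivalences standard\\
quasi-affine&$\DD(X)$&$T^*X$\\
projective, not uniruled&$\DD(X)/\langle\delta_x\rangle$&$(X,x)$\\
arbitrary&$\DD(X)/\langle\delta_x\rangle$&the stable birational class of $X$\\\bottomrule
\end{tabular}
\end{center}
We do not decide Conjecture~\ref{conj:orlov} for varieties satisfying neither (B) nor (P).

\subsection{Outline of the proofs}
After reduction modulo a large prime, an equivalence becomes a twisted Fourier--Mukai equivalence between cotangent bundles. The support of its kernel is proper over both factors, even when $X$ and $Y$ are not complete.

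If general points are not sent to points, then $T^*X$ is covered by a proper family of complete curves. Every deformation of a general curve of this family stays inside one fixed proper relation on $T^*X$. Under (B), a Frobenius pullback of such a curve can be moved to infinity while one of its points is held fixed, which contradicts properness. Under (P), we scale the curves into the zero section and let them approach the missing point, with the same result.

We obtain proper birational maps between the reductions of $T^*X$ and $T^*Y$. Their degrees are bounded independently of the prime, so one such map exists over $\C$. If $X$ is not $\A^1$-uniruled, this map preserves the cotangent fibers, and properness forces the induced map of bases to be an isomorphism.

\subsection{Comparison with earlier work}
The closest results on Conjecture~\ref{conj:orlov} known to us concern abelian varieties \cite{Fav12} and affine curves. For curves, Morita equivalences were described by Cannings and Holland \cite{CH94}; see also \cite{BW04}. Theorem~\ref{thm:standard} is a derived version of that description in all dimensions.

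The use of the center modulo $p$ goes back to the work of Tsuchimoto and of Belov-Kanel and Kontsevich on the Weyl algebra \cite{Tsu05,BKK05}. Tikaradze used it to obtain derived invariants \cite{Tik21}. When both varieties are affine, the isomorphism of cotangent bundles modulo $p$ is an instance of this method. In general the center has too few global sections, and Proposition~\ref{prop:nofamily} takes its place.

That proposition combines the quotient theorem of Campana and Koll\'ar with Mori's use of Frobenius \cite{Mor79}. The estimate in Lemma~\ref{lem:degree} follows Bitoun's bound for the $p$-support of a holonomic module \cite{Bit19}. The first step of Proposition~\ref{prop:base} is the cancellation argument of Iitaka and Fujita \cite{IF77}, in the form used by Dry\l o \cite{Dry05}.

\subsection{Organization}
Section~\ref{sec:prelim} treats kernels and their reductions. Section~\ref{sec:points} shows that general point objects are preserved. Section~\ref{sec:lift} proves Theorem~\ref{thm:cotangent}. Section~\ref{sec:base} proves Theorems~\ref{thm:main} and \ref{thm:delta}, and Section~\ref{sec:standard} proves Theorem~\ref{thm:standard}.

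\section{Preliminaries on kernels, reduction modulo $p$, and chains}\label{sec:prelim}

\subsection{Kernels}
Let $R$ be a field or a smooth finitely generated $\Z$-algebra. For $X$ smooth and quasi-projective over $R$, let $\cD_X$ be the sheaf of crystalline differential operators, that is, the enveloping algebra of $T_{X/R}$. Over $\C$ it is the usual sheaf.

The unbounded derived category of quasi-coherent left $\cD_X$-modules is compactly generated by the modules $\cD_X\otimes\OO_X(i)$. Its compact objects are the bounded complexes with coherent cohomology. By derived Morita theory \cite{Toe07} and the K\"unneth formula, every continuous $R$-linear functor between two such categories has the form
\[
\Phi_K(\cM)=Rp_{Y*}\bigl(K\otimes^{\mathbf L}_{\cD_X}\cM\bigr),
\]
where $K$ is a complex of quasi-coherent $\cD_X^{\op}\boxtimes\cD_Y$-modules. Composition corresponds to convolution, which commutes with base change in $R$.

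The kernel $K$ also defines a \emph{transposed} functor from right $\cD_Y$-modules to right $\cD_X$-modules. If $K$ has a convolution inverse, both functors are equivalences.

Fix an equivalence $\DD(X)\simeq\DD(Y)$ over $\C$, with kernel $K$ and inverse kernel $K'$. Choose smooth projective compactifications $j:X\to\overline X$ and $j':Y\to\overline Y$ whose boundaries are divisors, possibly empty. The morphisms $j$ and $j'$ are affine. Call a kernel $K$ \emph{finite} if
\begin{itemize}
\item $(j\times\id)_*K$ has bounded coherent cohomology over $\OO_{\overline X}\boxtimes\cD_Y$, and
\item $(\id\times j')_*K$ has bounded coherent cohomology over $\cD_X^{\op}\boxtimes\OO_{\overline Y}$.
\end{itemize}
A finite kernel is in particular compact. Since $\overline X$ is projective, its functor preserves compact objects.

\begin{lemma}\label{lem:finite}
The kernels $K$ and $K'$ are finite.
\end{lemma}
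\begin{proof}
Convolve $(j\times\id)_*K$ with perfect complexes on $\overline X\times\overline X$. The structure sheaf of the diagonal returns $(j\times\id)_*K$. An external product $F_1\boxtimes F_2$ of perfect complexes gives
\[
F_1\boxtimes\Phi_K(\cD_X\otimes F_2|_X),
\]
which is bounded and coherent because an equivalence preserves compact objects. Such external products generate all perfect complexes under shifts, cones, and direct summands. This proves the first condition. The transposed equivalence gives the second, and the argument for $K'$ is identical.
\end{proof}

\subsection{Spreading out}
Choose a subring $R\subset\C$, smooth and finitely generated over $\Z$, over which the varieties and their compactifications have smooth models with geometrically connected fibers. We shall enlarge $R$ finitely many times within this class of subrings. In particular, we may assume that (B), (P), or quasi-affineness holds on every geometric fiber whenever it holds over $\C$.

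We shall also use generic freeness. For a coherent $\cD$-module with a good filtration, the associated graded module is finite over a finitely generated commutative algebra. After localizing $R$, all graded pieces are therefore flat, and so is the module.

\begin{lemma}\label{lem:spread}
After enlarging $R$, the kernels $K$ and $K'$ descend to mutually inverse finite kernels over $R$, with $R$-flat cohomology sheaves.
\end{lemma}
\begin{proof}
The kernels are compact, so they descend to compact objects $K_R$ and $K'_R$. By generic freeness we may assume that their cohomology sheaves are flat, and hence commute with base change.

Let $\overline U\subset\overline X_R$ be an affine open on which the boundary has an equation $f$. Put $U=\{f\neq0\}$, and let $V\subset Y_R$ be affine. Let $E$ be the module of sections over $U\times V$ of a cohomology sheaf of $K_R$, and put $A=\OO(\overline U)\otimes_R\cD(V)$. By Lemma~\ref{lem:finite}, we can choose finitely many generators $e_i$ of $E$ over $\cD(U)^{\op}\otimes_R\cD(V)$ that also generate $E_\C$ over $A_\C$.

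The ring $\cD(U)$ is generated by $\OO(\overline U)$, the element $f^{-1}$, and finitely many vector fields $v_l$ on $\overline U$. The finitely many relations
\[
e_if^{-1}\in\textstyle\sum_mAe_m,\qquad e_iv_l\in\sum_mAe_m
\]
hold over $\C$, so they hold after enlarging $R$. Then $\sum_mAe_m$ is stable under $\cD(U)$ and equals $E$. Using finite affine covers, and arguing in the same way on the other side and for $K'$, we obtain finite kernels.

Their functors preserve compact objects, so both convolutions of $K_R$ and $K'_R$ are compact. The identity kernels are also compact. An isomorphism over $\C$ between compact objects descends to a finitely generated subring. Thus the kernels are mutually inverse after one more enlargement.
\end{proof}

\subsection{The Azumaya description}
A \emph{reduction} is a homomorphism $s:R\to k=\overline{\mathbb F}_p$, for some prime $p$. Put
\[
M=T^*X_s,\qquad N=T^*Y_s.
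\]
For a smooth $k$-variety $W$ of dimension $n$, the center of $\cD_W$ is the algebra of functions on the cotangent bundle of the Frobenius twist $W^{(1)}$. Over this center, $\cD_W$ is an Azumaya algebra of degree $p^n$ \cite[Theorem 2.2.3]{BMR08}. In \'etale coordinates, the center is generated by the $p$-th powers of functions and of the coordinate vector fields.

We apply this to the reduction $s'=\mathrm{Fr}_k^{-1}\circ s$, for which $X_{s'}^{(1)}=X_s$. We obtain Azumaya algebras $\cA$ on $M$ and $\cB$ on $N$. The kernel $K_{s'}$ becomes a bounded coherent complex $\cK$ of $\cA^{\op}\boxtimes\cB$-modules, and it defines an equivalence
\[
\Phi_s:\Db(M,\cA)\xrightarrow{\sim}\Db(N,\cB).
\]
Let $\Lambda_s\subset M\times N$ be the support of $\cK$. For a closed point $a\in M$, let $\cS_a$ be the simple $\cA$-module supported at $a$. With $n=\dim X$, we have
\begin{equation}\label{eq:fiber}
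\cK|^{\mathbf L}_{\{a\}\times N}\cong\Phi_s(\cS_a)^{\oplus p^n},
\qquad
\Ext^\bullet(\cS_a,\cS_a)\cong{\textstyle\bigwedge^\bullet}T_aM.
\end{equation}
The second formula holds because $\cA$ splits over the completed local ring at $a$.

\begin{lemma}\label{lem:support}
Both projections from $\Lambda_s$ are proper and surjective, with connected fibers over closed points. Moreover, $\dim X=\dim Y$.
\end{lemma}
\begin{proof}
The morphism $M\times N\to\overline X_s\times N$ is affine, and the pushforward of $\cK$ is coherent by Lemma~\ref{lem:spread}. Hence $\Lambda_s$ is finite over $\overline X_s\times N$ and proper over $N$. The other finiteness condition gives properness over $M$.

By \eqref{eq:fiber}, the fiber over $a$ is the support of the nonzero indecomposable object $\Phi_s(\cS_a)$. It is therefore nonempty and connected. The transposed equivalence treats the fibers over $N$.

Finally, $E=\Phi_s(\cS_a)$ has proper support and $\omega_N$ is trivial. Serre duality pairs $\Ext^i(E,E)$ perfectly with $\Ext^{\dim N-i}(E,E)$. By \eqref{eq:fiber}, these groups are nonzero exactly for $0\leq i\leq\dim M$. Thus $\dim M=\dim N$.
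\end{proof}

\subsection{Quotients by chains}
We use the following theorem of Campana \cite{Cam81}, in the form proved by Koll\'ar in arbitrary characteristic \cite[Theorem IV.4.16]{Kol96}.

\begin{theorem}\label{thm:quotient}
Let $P\xleftarrow{u}G\xrightarrow{v}W$ be surjective morphisms of normal projective varieties over an algebraically closed field, and suppose that $v$ has connected fibers. Call two points of $P$ equivalent if they are joined by a connected chain of sets $u(v^{-1}(w))$. Then there are a dense open subset $P^0\subset P$, a proper morphism $q:P^0\to Q$, and an integer $\ell$ with the following properties. Every fiber of $q$ is an equivalence class, and any two of its points are joined by a chain of length at most $\ell$.
\end{theorem}

\section{Point objects on cotangent bundles}\label{sec:points}
In this section we fix a reduction $s$, write $X$ for $X_s$, and assume (B) or (P).

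\subsection{Proper families of complete curves}
\begin{proposition}\label{prop:nofamily}
Let $\Gamma\subset M\times N$ be an irreducible closed subset that is proper over both factors and dominates $M$. Then $\Gamma\to N$ is generically finite onto its image.
\end{proposition}
\begin{proof}
Suppose not. Let $\widetilde\Gamma$ be the normalization, and let $\widetilde\Gamma\to W$ be the Stein factorization of its map to $N$. The fibers over $W$ are complete, connected, and of positive dimension. They map finitely to $M$, and their images cover $M$.

Extend the diagram $M\leftarrow\widetilde\Gamma\to W$ to normal projective compactifications. Both original maps are proper, so $\widetilde\Gamma$ is the full preimage of $M$ and also the full preimage of $W$. Hence a chain that meets $M$ is contained in $M$. After shrinking its base, Theorem~\ref{thm:quotient} gives a proper morphism
\[
q:M^0\longrightarrow Q
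\]
on a dense open subset of $M$. Every point of $M^0$ lies on a complete curve contained in a fiber of $q$.

Let $\cR\subset M\times M$ be the set of pairs joined by a chain of length at most $\ell$. It is the image of an iterated fiber product of copies of $\widetilde\Gamma$, taken alternately over $W$ and $M$. Thus $\cR$ is closed and proper over both factors. It contains $M^0\times_QM^0$.

Let $C$ be a smooth complete connected curve with a nonconstant map to a fiber of $q$. The map consists of a morphism $f:C\to X$ and a section $\xi\in H^0(C,f^*\Omega_X)$. The morphism $f$ is nonconstant because $M\to X$ is affine. We claim that, for every $\sigma\in H^0(C,f^*\Omega_X)$,
\begin{equation}\label{eq:rigid}
\bigl((\xi+t\sigma)(c),(\xi+t\sigma)(c')\bigr)\in\cR
\qquad\text{for all }c,c'\in C,\ t\in k.
\end{equation}
Indeed, let $Q'\subset Q$ be an affine neighborhood of the point $q(\xi(C))$. Since $C$ is complete, the curve $(\xi+t\sigma)(C)$ lies in $q^{-1}(Q')$ for all $t$ in a neighborhood of $0$. For these $t$, its image in $Q'$ is a point. This proves \eqref{eq:rigid} for general $t$, and hence for all $t$ because $\cR$ is closed.

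\smallskip\noindent\emph{Case \textup{(B)}.}
Choose $C$ so that $f(C)$ is not contained in the zero locus of a nonzero section of $\omega_X^m\otimes H^{-1}$. Then $\deg f^*\Omega_X>0$. Replacing $C$ by a Frobenius cover multiplies this degree by $p$ and does not change the genus $g$. We may therefore assume that $\deg f^*\Omega_X>ng$. For a point $c\in C$, Riemann--Roch gives
\[
\chi\bigl(C,f^*\Omega_X(-c)\bigr)=\deg f^*\Omega_X-ng>0.
\]
Choose $\sigma\neq0$ with $\sigma(c)=0$, and a point $c'$ with $\sigma(c')\neq0$. By \eqref{eq:rigid}, the fiber of $\cR$ over $\xi(c)$ contains the affine line
\[
\{\xi(c')+t\sigma(c')\mid t\in k\}.
\]
This line is closed in $M$, whereas the fiber is complete. This is a contradiction.

\smallskip\noindent\emph{Case \textup{(P)}.}
Identify $X$ with the zero section, and put $\cR_0=\cR\cap(X\times X)$. It is proper over both factors. Taking $\sigma=-\xi$ and $t=1$ in \eqref{eq:rigid} gives $f(C)\times f(C)\subset\cR_0$.

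For general $z\in X$, it follows that $\cR_0$ contains an irreducible curve in $\{z\}\times X$ through $(z,z)$. Also, for general $z$, every irreducible component of $\cR_0$ through $(z,z)$ contains the diagonal. Hence some component $Z$ strictly contains the diagonal, and $\dim Z>n$.

Let $Z^+$ be the closure of $Z$ in $X^+\times X^+$. It contains $(x,x)$, and its fiber over $x$ under the first projection has positive dimension at that point. Thus $(x,z)\in Z^+$ for some $z\in X$. But $Z$ is proper over the second factor, so it is closed in $X^+\times X$. This is again a contradiction.
\end{proof}

\subsection{The birational component of the kernel}
\begin{proposition}\label{prop:graph}
The support $\Lambda_s$ has an irreducible component $\Gamma_s$ which, with its reduced structure, is proper and birational over both $M$ and $N$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:support}, some component $\Gamma_s$ dominates $M$. Proposition~\ref{prop:nofamily} gives
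\[
2n\leq\dim\Gamma_s\leq\dim N=2n,
\]
so $\Gamma_s$ is generically finite and dominant over both factors.

For general $a\in M$, the fiber of $\Gamma_s$ over $a$ is finite and avoids the other components of $\Lambda_s$. Since the fiber of $\Lambda_s$ is connected, it is a single point $b$. The object $\Phi_s(\cS_a)$ is supported at $b$, has endomorphism algebra $k$, and has no negative self-extensions. Such an object is a shift of $\cS_b$. This is \cite[Lemma 4.5]{Huy06}, applied after splitting $\cB$ over the completed local ring at $b$.

Choose a dense open subset of $M$ over which $\Lambda_s$ is finite and the pushforwards of the cohomology sheaves of $\cK$ are locally free. By \eqref{eq:fiber}, their total rank is $p^n\dim_k\cS_b=p^{2n}$.

On the other hand, some cohomology sheaf has nonzero fiber at the generic point of $\Gamma_s$. That fiber is a module over a central simple $k(\Gamma_s)$-algebra of degree $p^{2n}$, so its dimension over $k(\Gamma_s)$ is at least $p^{2n}$. Therefore
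\[
p^{2n}\,[k(\Gamma_s):k(M)]\leq p^{2n},
\]
and $\Gamma_s\to M$ is birational. The transposed equivalence gives the same conclusion over $N$.
\end{proof}

\section{Return to characteristic zero}\label{sec:lift}
We continue to assume (B) or (P).

\subsection{A uniform degree bound}
Choose nonempty affine opens $U\subset X$ and $V\subset Y$ with \'etale coordinates, and spread them out over $R$ with nonempty fibers. Put $W=U\times V$ and $d=2n$. Let $f_1,\ldots,f_r$ generate $\OO(W)$, and let $\partial_1,\ldots,\partial_d$ be the coordinate vector fields. They define a closed embedding
\begin{equation}\label{eq:embedding}
T^*W\subset\A_R^{r+d}.
\end{equation}
Each $\Gamma_s$ meets $T^*W_s$, because it is irreducible and dominates both factors.

\begin{lemma}\label{lem:degree}
After enlarging $R$, the degree of $\Gamma_s\cap T^*W_s$ in \eqref{eq:embedding} is bounded independently of $s$.
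\end{lemma}
\begin{proof}
The coordinates identify $D=\cD(U)^{\op}\otimes_R\cD(V)$ with $\cD(W)$. Let $E$ be the module of sections over $W$ of the direct sum of the cohomology sheaves of $K_R$. We do not know that $E_\C$ is holonomic, so we use
\[
P=\Ext^d_D(E,D).
\]
The characteristic variety of $\Ext^i(E_\C,D_\C)$ has codimension at least $i$ \cite[Theorem 2.6.7]{HTT08}. Hence $P_\C$ is holonomic. By generic freeness, we may assume that all $\Ext^i_D(E,D)$ are flat over $R$ and commute with reduction.

Let $Z$ be the center of $D_{s'}$, and let $\mathfrak p\subset Z$ be the ideal of $\Gamma_s\cap T^*W_s$. Since $\Gamma_s$ is a component of the support, $(E_{s'})_{\mathfrak p}$ is nonzero and of finite length over the regular local ring $Z_{\mathfrak p}$, which has dimension $d$. The reduced trace identifies $D_{s'}$ with $\Hom_Z(D_{s'},Z)$. Consequently
\[
(P_{s'})_{\mathfrak p}\cong\Ext^d_{Z_{\mathfrak p}}\bigl((E_{s'})_{\mathfrak p},Z_{\mathfrak p}\bigr)\neq0.
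\]
As $D_{s'}$ is Azumaya of degree $p^d$, the rank of $P_{s'}/\mathfrak pP_{s'}$ over $Z/\mathfrak p$ is at least $p^d$.

Choose $w\geq1$ such that every $\partial_l(f_i)$ is a polynomial of degree at most $w$ in $f_1,\ldots,f_r$. Filter $D$ by giving each $f_i$ weight one and each $\partial_l$ weight $w$. The associated graded algebra is commutative and finitely generated. Let $F_\bullet P$ be the filtration defined by a finite set of generators. After localizing $R$, its graded pieces are locally free of finite rank. The holonomic module $P_\C$ has Gelfand--Kirillov dimension at most $d$. Hence there is a constant $c$, independent of $s$, such that
\[
\dim_kF_jP_{s'}\leq c(j+1)^d\qquad(j\geq0).
\]

Now fix $s$. Choose $p^d$ elements of $P_{s'}$ whose classes are linearly independent over $Z/\mathfrak p$. They lie in some $F_{j_0}$, where $j_0$ may depend on $s$. Up to signs, the coordinates of \eqref{eq:embedding} on $\Spec Z$ are the central elements $f_i^p$ and $\partial_l^p$, of weight at most $wp$. If $h(j)$ denotes the affine Hilbert function of $Z/\mathfrak p$ in these coordinates, then
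\[
p^dh(j)\leq c(wpj+j_0+1)^d.
\]
Dividing by $p^dj^d$ and letting $j\to\infty$ bounds the degree by $d!\,cw^d$.
\end{proof}

\begin{proposition}\label{prop:family}
There are an integral scheme $S$, of finite type over $R$ and dominating $\Spec R$, and a closed subscheme $\mathcal G\subset(T^*X\times T^*Y)_S$ with the following properties.
\begin{enumerate}
\item Every geometric fiber of $\mathcal G$ is integral, and is proper and birational over both factors.
\item Over a dense set of closed points of $S$, the geometric fibers are varieties $\Gamma_s$ from Proposition~\ref{prop:graph}.
\end{enumerate}
\end{proposition}
\begin{proof}
Integral subvarieties of a fixed projective space, of fixed dimension and bounded degree, have finitely many Hilbert polynomials over all algebraically closed fields \cite[\S2]{Gro61}. By Lemma~\ref{lem:degree}, the projective closures of the varieties $\Gamma_s\cap T^*W_s$ therefore give points of a finite type part of the Hilbert scheme of $\PP_R^{r+d}$.

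These points lie over all closed points of $\Spec R$. Hence some irreducible component $S$ of their reduced closure dominates $\Spec R$, and the points it contains are dense in it. Intersect the universal family with $(T^*W)_S$, and let $\mathcal G$ be its schematic closure in $(T^*X\times T^*Y)_S$. After shrinking $S$, this closure commutes with passage to fibers, which gives (2).

The conditions in (1) are constructible on $S$ \cite[\S9]{EGA}. They hold on a dense subset, so they hold after shrinking $S$ again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cotangent}}
From now on, $M=T^*X$ and $N=T^*Y$ denote the complex varieties.

\begin{lemma}\label{lem:small}
A proper birational map $\gamma:N\dashrightarrow M$ restricts to an isomorphism between open subsets whose complements have codimension at least two. If $\gamma$ is a morphism, it is an isomorphism.
\end{lemma}
\begin{proof}
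Let $a:G\to M$ and $b:G\to N$ be the projections from a resolution of the graph. Choose nowhere vanishing volume forms $v_M$ and $v_N$. Regular top-degree forms descend along proper birational morphisms of smooth varieties. Hence each of $a^*v_M$ and $b^*v_N$ is a multiple of the other by a regular function.

Their zero loci are the exceptional loci of $a$ and $b$, which therefore coincide. This proves the first assertion. If $\gamma$ is a morphism, take $G=N$; the common exceptional locus is then empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cotangent}]
Extend $R\subset\C$ to an embedding of the function field of $S$ into $\C$. The corresponding fiber $\Gamma$ of $\mathcal G$ is the graph of a proper birational map $N\dashrightarrow M$.

If $X$ is quasi-affine, so is $M$. The complete fibers of $\Gamma\to N$ are then finite, and $\Gamma\to N$ is an isomorphism by Zariski's main theorem. Lemma~\ref{lem:small} gives $N\cong M$.
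\end{proof}

\section{Reconstruction of the base}\label{sec:base}

\subsection{Proper birational maps of cotangent bundles}
The next statement requires no compatibility with the symplectic forms.

\begin{proposition}\label{prop:base}
Let $\gamma:T^*Y\dashrightarrow T^*X$ be a proper birational map, and suppose that $X$ is not $\A^1$-uniruled. Then $\gamma$ is an isomorphism covering an isomorphism $Y\to X$.
\end{proposition}
\begin{proof}
\emph{Descent to the bases.}
By Lemma~\ref{lem:small}, $\gamma$ is defined on an open subset $N^\circ$ whose complement has codimension at least two. The morphism
\[
(N\times_YN)\times\A^1\longrightarrow N,\qquad(\eta,\eta',t)\longmapsto\eta+t\eta',
\]
is smooth. The preimage of $N\setminus N^\circ$ has codimension at least two, so it does not dominate $N\times_YN$. For a dense open $T\subset N\times_YN$, we obtain a dominant morphism
\[
T\times\A^1\longrightarrow N^\circ\xrightarrow{\gamma}M\longrightarrow X.
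\]
By hypothesis it is constant along $\A^1$. Thus $\gamma$ covers a dominant rational map $h:Y\dashrightarrow X$.

We now have inclusions $\C(X)\subset\C(Y)\subset\C(M)$. The first extension is finite, since $\dim X=\dim Y$, and $\C(X)$ is algebraically closed in $\C(M)$. Hence $h$ is birational.

\smallskip\noindent\emph{Reduction to the cotangent map of $h$.}
By Lemma~\ref{lem:small}, the prime divisors of $M$ and of $N$ define the same valuations. Those that are nontrivial on $\C(X)=\C(Y)$ are exactly the preimages of the prime divisors of $X$, respectively of $Y$. Hence $X$ and $Y$ have the same local rings in codimension one. We may identify, by means of $h$, an open subset $U$ of both whose complements have codimension at least two.

For an affine open $U'\subset U$, the rings of functions on its preimages in $M$ and $N$ are intersections of the same discrete valuation rings. Thus $\gamma$ restricts to an automorphism of $T^*U$ over $U$. This is an automorphism of the $\OO_U$-algebra $\Sym T_U$. It and its inverse extend across $X\setminus U$, because every $\Sym^iT_X$ is locally free.

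Let $\alpha$ be the resulting automorphism of $M$ over $X$. Then $\gamma_0=\alpha^{-1}\gamma$ is a proper birational map that restricts to the identity of $T^*U$.

\smallskip\noindent\emph{Regularity of $h$.}
The closure $Z\subset X\times Y$ of the graph of $h$ is a closed subset of the graph of $\gamma_0$, through the zero sections. Hence $Z$ is proper over $X$ and $Y$. Let $\widetilde Z$ be a resolution, with projections $a:\widetilde Z\to X$ and $b:\widetilde Z\to Y$. We claim that
\begin{equation}\label{eq:lattices}
a^*\Omega_X=b^*\Omega_Y\quad\text{inside }\Omega_{\widetilde Z}.
\end{equation}
A section $\beta$ of $b^*\Omega_Y$ on an open set $O$ is a morphism $O\to N$. By the valuative criterion, it lifts to the graph of $\gamma_0$ at every codimension one point of $O$. Projecting to $M$ shows that the rational form $\beta$ belongs to $a^*\Omega_X$ at those points. Since $a^*\Omega_X$ is locally free, $\beta$ belongs to it on all of $O$. Symmetry proves \eqref{eq:lattices}.

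It follows that $da$ and $db$ have the same kernel at every point. The fibers of $a$ are connected and the characteristic is zero, so $b$ is constant on each of them. Thus $Z\to X$ is bijective, proper, and birational, and is an isomorphism. The same holds for $Z\to Y$. Therefore $h$ is an isomorphism, and so are $\gamma_0$ and $\gamma$.
\end{proof}

\subsection{Proof of the reconstruction theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:base} to the map given by Theorem~\ref{thm:cotangent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
By Kashiwara's theorem \cite[Theorem 1.6.1]{HTT08}, the coherent $\cD_X$-modules supported at $x$ are the finite sums of copies of $\delta_x$. The Serre quotient by these modules is $\coh\cD_{X\setminus\{x\}}$. The bounded derived category of a Serre quotient is the corresponding Verdier quotient \cite[Theorem 3.2]{Miy91}, so
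\[
\DD(X)/\langle\delta_x\rangle\simeq\DD(X\setminus\{x\}).
\]
The variety $X\setminus\{x\}$ satisfies (P) and is not $\A^1$-uniruled. Theorem~\ref{thm:main} gives $X\setminus\{x\}\cong Y\setminus\{y\}$.

The closure of the graph of this isomorphism in $X\times Y$ is obtained by adding the single point $(x,y)$. Both projections are then bijective and birational, hence isomorphisms.
\end{proof}

\section{Equivalences of quasi-affine varieties}\label{sec:standard}
It remains to identify the kernel over $\C$ when $X$ is quasi-affine.

\begin{proof}[Proof of Theorem~\ref{thm:standard}]
By Theorem~\ref{thm:main}, $Y$ is quasi-affine as well. For every reduction, the fibers of $\Lambda_s\to T^*X_s$ are complete and connected subsets of a quasi-affine variety. They are therefore points, and $\Lambda_s=\Gamma_s$.

By Proposition~\ref{prop:base}, the generic fiber of the family $\mathcal G$ in Proposition~\ref{prop:family} projects onto the graph of an isomorphism of the bases. The same holds over a dense open subset of $S$. Hence, for reductions lying over a dense subset of $\Spec R$, the image of $\Lambda_s$ in $X_s\times Y_s$ is the graph of an isomorphism.

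Let $\Sigma\subset(X\times Y)_R$ be the support of $K_R$ as a complex of sheaves. It is closed, and its formation commutes with reduction after localizing $R$. To see this, give each cohomology sheaf the good filtration generated by an $\OO$-coherent subsheaf $F_0$. The sheaf has the same support as $F_0$. Once the graded pieces are flat, the reduction of $F_0$ is a generating subsheaf of the reduction.

Thus $\Sigma_s$ is the closure of the image of $\Lambda_s$. For a dense set of reductions, it is irreducible and maps bijectively to both factors. By constructibility the same is true of $\Sigma_\C$. By Zariski's main theorem, $\Sigma_\C$ is the graph of an isomorphism $g:X\to Y$.

Kashiwara's theorem now shows that $K$ is the direct image of a complex on this graph. In other words,
\[
\Phi_K(\cM)\cong g_*(\cL\otimes^{\mathbf L}_{\OO_X}\cM)
\qquad\text{for some }\cL\in\DD(X).
\]
The module $\mathcal H^i(\cL)\otimes_{\OO_X}\cD_X$ is coherent, since $\Phi_K(\cD_X)$ is compact. It is isomorphic to the induced module $\cD_X\otimes_{\OO_X}\mathcal H^i(\cL)$. As $\cD_X$ is faithfully flat over $\OO_X$, each $\mathcal H^i(\cL)$ is $\OO_X$-coherent, and hence is a vector bundle with integrable connection.

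For a point $x\in X$, the object $\Phi_K(\delta_x)$ is a direct sum of shifts of $\delta_{g(x)}$. The number of summands is the total rank of these bundles. Since $\delta_x$ is indecomposable, that rank is one, so $\cL$ is a shifted line bundle with integrable connection.

Conversely, every functor of the stated form is an equivalence. Its values on the delta functions determine $g$ and the shift, and its value on $\OO_X$ then determines $\cL$. This gives the description of $\Aut\DD(X)$.
\end{proof}

\begin{remark}
For affine $X$, the group in Theorem~\ref{thm:standard} is the derived Picard group of $\cD(X)$. The theorem applies, for instance, to every smooth connected closed subvariety of an algebraic torus. The Fourier transform of the Weyl algebra shows that it fails for $X=\A^1$.
\end{remark}

\end{document}
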